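# The least packable disk in every symmetry class, with sharp stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Reinhardt's conjecture, that the smoothed octagon has the least packing density among centrally symmetric convex disks, was proved in 2026 with computer assistance. We strengthen it in two ways. First, the excess density of a disk is at least a constant times its squared Banach–Mazur distance from the smoothed octagon, and the exponent is optimal. Second, for every even $n$ we determine the least packable disk with $n$-fold rotational symmetry. It is a smoothed regular $(6m+2)$-gon or a circle. The proof does not use the 2026 theorem and can be checked by hand.

## 1. Introduction

A *disk* is a compact convex set $K=-K\subset\mathbb C$ with nonempty interior. Write $|K|$ for its area and $\delta(K)$ for its lattice packing density. By Fejes Tóth [2], $\delta(K)$ is also its packing density by congruent copies. The logarithmic Banach–Mazur distance is
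$$d(K,K')=\min\{\log t:\ K\subset LK'\subset tK,\ L\in GL_2(\mathbb R)\}.$$
By John's theorem, $d\le\log 2$.

Let $N=6m+2$ with $m\ge1$, and let $L_j$ be the successive side lines of a regular $N$-gon. Round the corner between $L_j$ and $L_{j+1}$ by the hyperbola tangent to both and asymptotic to $L_{j-m}$ and $L_{j+m+1}$. The result is the *smoothed $N$-gon* $O_N$. Let $O_\infty$ be the circular disk. For $N=8,14,20,\infty$ the densities are approximately $0.90241$, $0.90605$, $0.90661$, $0.90690$; see (12).

**Previous results.** Reinhardt [9] conjectured that $O_8$ minimizes $\delta$, and Nazarov [8] proved that it is a local minimizer. Hales [3] proved that a piecewise analytic minimizer is a smoothed polygon. Hales and Vajjha [5] removed the analyticity assumption. Hales [4] showed that every $O_{6m+2}$ satisfies Pontryagin's necessary conditions.

The best previous result is the conjecture itself: $\delta(K)\ge\delta(O_8)$, with equality only for linear images of $O_8$. Xue [11] gave a long computer-assisted proof. He reports independent proofs by Vu-Le (formalized in Lean) and Schmutz (computer-assisted). A computer-assisted synthesis by Hales is reported in [10]. I know these last three works only through those accounts.

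**The new result.** For even $n\ge2$, let $\mathcal K_n$ be the class of disks invariant under rotation by $2\pi/n$. Thus $\mathcal K_2$ contains all disks. Put
$$N=N(n)=\begin{cases}8,&n=2,\\ n,&n\equiv2\pmod 6,\ n\ge8,\\ 2n,&n\equiv4\pmod 6,\\ \infty,&n\equiv0\pmod 6.\end{cases}$$

**Theorem.** *For every even $n\ge2$ there is $c_n>0$ such that every $K\in\mathcal K_n$ satisfies*
$$\delta(K)\ \ge\ \delta(O_N)+c_n\,d(K,O_N)^2 .$$
*In particular, $O_N$ is the unique minimizer in $\mathcal K_n$ up to linear maps. For $n=2$ and for $n\equiv4\pmod6$, the exponent $2$ cannot be lowered.*

To my knowledge, the stability estimate and its sharpness are new. So is the determination of the minimizer for all $n\ge10$ not divisible by $3$. It shows that each of Hales's extremals $O_{6m+2}$ is the global minimizer in its symmetry class. The case $6\mid n$ is elementary and is included for completeness. The constants $c_n$ are not computed.

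**Method.** We cut the boundary into $3N$ arcs at the vertices of $N/2$ inscribed hexagons. Section 3 bounds the area between consecutive hexagons, sharply at $O_N$. Section 4 chooses the hexagons by a topological argument. What remains is an inequality in three Fourier coefficients, proved in Section 6. The description of the boundary by a moving hexagon is due to Reinhardt and Mahler, and our frames follow [3, 5].

All decimal bounds are rounded in the safe direction.

## 2. Balanced disks

Write $v\wedge v'=\operatorname{Im}(\bar vv')$ and $\omega=e^{2\pi i/3}$. A *frame* is a real linear map $g(\zeta)=\alpha\zeta+\beta\bar\zeta$ with $\det g=|\alpha|^2-|\beta|^2>0$. Its *vertices* are the images of the sixth roots of unity. It is *inscribed* in $K$ if its vertices lie on $\partial K$. Let $D(K)$ be the least determinant of an inscribed frame, and call the inscribed frames attaining it *critical*.

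A lattice is *admissible* for $K$ if it meets $\operatorname{int}K$ only at $0$. It is *critical* if it is admissible of least determinant. We use two classical results; see also [6].

* **Minkowski** [1, §V.8.3]. The vertices of an inscribed frame generate an admissible lattice, and every critical lattice arises in this way. Unless $K$ is a parallelogram, such a lattice has no other points on $\partial K$. Consequently $\delta(K)=|K|/(\sqrt{12}\,D(K))$, and $D$ is monotone and continuous.
* **Mahler** [7]. Suppose that $K$ is not a parallelogram and that $D(K'')<D(K)$ for every disk $K''\subsetneq K$. Then every point of $\partial K$ lies on exactly one critical lattice.

Call $K$ *balanced* if $D(K)=1$ and each boundary point equals $g(1)$ for exactly one critical frame $g$.

**Lemma 1.** *Every $K\in\mathcal K_n$ with $D(K)=1$ contains some $K'\in\mathcal K_n$ with $D(K')=1$ that is balanced or a parallelogram.*

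*Proof.* By Blaschke selection, choose $K'\subset K$ of least area with $K'\in\mathcal K_n$ and $D(K')=1$. Let $v$ be an extreme point of $K'$. Remove from $K'$ the open $\varrho$-neighbourhood of the rotation orbit of $v$, and take the convex hull $K_\varrho$. Then $v\notin K_\varrho$, so $D(K_\varrho)<1$ for small $\varrho$. A critical frame of $K_\varrho$ is therefore not inscribed in $K'$, and so has a vertex within $\varrho$ of the orbit. Letting $\varrho\to0$ shows that $v$ is a vertex of a critical frame of $K'$.

Suppose $K'$ is not a parallelogram, and let $K''\subset K'$ be a disk with $D(K'')=1$. Every critical lattice of $K'$ is critical for $K''$, so its six points on $\partial K'$ lie in $K''$. Hence $K''$ contains all extreme points of $K'$, and $K''=K'$. Now apply Mahler's theorem. ∎

Let $K$ be balanced. By compactness, $g\mapsto g(1)$ is a homeomorphism from the critical frames to $\partial K$. The map $g(1)\mapsto g(e^{i\pi/3})$ is a homeomorphism of $\partial K$ without fixed points, so it preserves orientation. Thus all six vertices move counterclockwise together.

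A *link* is a pair of critical frames $g,g'$ with $g'(1)$ strictly between $g(1)$ and $g(e^{i\pi/3})$. Its three *arcs* run along $\partial K$ from $g(\omega^j)=M_j-C_j$ to $g'(\omega^j)=M_j+C_j$, for $j\in\mathbb Z/3$. Write $g^{-1}g'(\zeta)=A\zeta+B\bar\zeta$, so that $|A|^2-|B|^2=1$. Put
$$\sigma=\operatorname{Im}A,\qquad u=|B|^2,\qquad W=4\,C_1\wedge C_2=\tfrac{\sqrt3}{2}\det(g'-g)=\sqrt3\,(1-\operatorname{Re}A),$$
$$t_j=g(\omega^j)\wedge g'(\omega^j)=\sigma+\operatorname{Im}(B\omega^j)>0 .$$
In particular $\sigma>0$. Let $S$ be the total area between the three arcs and their chords. The three sectors joining the arcs to the origin have total area $\frac32\sigma+S$.

Arc 1 precedes arc 2 within one half of $\partial K$. By convexity,
$$v\wedge v'\ge0\quad\text{for all forward chords $v$ of arc 1 and $v'$ of arc 2.}\tag{1}$$
In particular $W\ge0$, that is, $\operatorname{Re}A\le1$.

If $g'$ is close to $g$, it follows that $|B|\le\sigma$. Since $\alpha'=\alpha A+\beta\bar B$ and $|\beta|<|\alpha|$, we get $\operatorname{Im}(\alpha'/\alpha)>0$. So $\arg\alpha$ increases strictly. Also $\alpha$ has the same winding number as $g(1)=\alpha+\beta$, namely $1$. The critical frames are therefore parametrized, continuously and in counterclockwise order, by $\theta=\arg\alpha\in\mathbb R/2\pi\mathbb Z$:
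$$g_\theta(\zeta)=e^{i\theta}\Big(\sqrt{1+|\eta(\theta)|^2}\;\zeta+\eta(\theta)\bar\zeta\Big).$$
Relabelling the vertices gives $\eta(\theta+\pi/3)=\bar\omega\eta(\theta)$. If $K\in\mathcal K_n$, then also $\eta(\theta+2\pi/n)=\eta(\theta)$.

## 3. The link inequality

For $0\le\lambda<1$ define
$$\Phi(\lambda)=\int_{-1}^1\frac{\lambda(1-q^2)}{1+\lambda q}\,dq=\sum_{j\ge0}\frac{4\lambda^{2j+1}}{(2j+1)(2j+3)},\qquad G(W,X)=\frac W4\,\Phi\Big(\frac WX\Big).$$
The series shows that $G$ is convex on $0\le W<X$. For $\lambda\le0.21$ it gives $\Phi(\lambda)\le1.35\lambda$ and $\Phi'(\lambda)\le1.38$.

Fix $0<b\le0.04$. For a link, put
$$X=\sigma+b+u/b,\qquad \lambda=W/X,\qquad X_j=t_{j+1}+t_{j+2}-t_j,$$
$$d_j=X-X_j=|B+ib\,\omega^{-j}|^2/b .$$
The three points $-ib\,\omega^{-j}$ are at mutual distance $\sqrt3\,b$. A weighted sum of squared distances is least at the weighted centroid. Hence, for all $y_j\ge0$,
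$$3b\sum_{j<k}y_jy_k\le\Big(\sum y_j\Big)\Big(\sum d_jy_j\Big).\tag{2}$$
If $W>0$, write the area between arc $j$ and its chord as $\frac W4J_j$. Put $J=\sum J_j$ and $\Theta=\sum d_jJ_j/X$.

**Lemma 2.** *If $W\le1.59\,b$, then $\lambda\le0.21$ and $S\ge G(W,X)$. If also $W>0$, then*
$$J\ge\Phi(\lambda)+\tfrac1{200}\min(\lambda,\Theta).$$

*Proof.* The case $W=0$ is trivial, so let $W>0$. We have $W\le0.0636$ and $\sigma^2\ge1-(1-W/\sqrt3)^2\ge1.13W$. Hence $1/\lambda\ge\sqrt{1.13/W}+1/1.59>4.8$.

*Coordinates.* The vertices $v_j$ of an intermediate frame move along the three arcs, with $v_0+v_1+v_2=0$ and $v_1\wedge v_2=\sqrt3/2$. Let $e_j=\frac4W(v_j-M_j)\wedge C_j\ge0$ be their normalized heights over the chords, and let $e=\sum e_j$. We can write
$$v_1=M_1+pC_1-e_1C_2,\qquad v_2=M_2+qC_2+e_2C_1.$$
Then $e_0=p-q+e_1+e_2$ and $v_0=M_0+(q-e_1)C_0-e_0C_1$. By (1), both $p$ and $q$ are nondecreasing from $-1$ to $1$. So is $\tau=(p+q)/2$.

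The values of $v_1\wedge v_2$ at the two ends give $M_1\wedge M_2+W/4=\sqrt3/2$ and $C_1\wedge M_2=-M_1\wedge C_2$. Since $M_j\wedge C_j=t_j/2$, expanding $M_0\wedge C_0$ gives $C_1\wedge M_2=X_0/4$. The equation $v_1\wedge v_2=\sqrt3/2$ now reads
$$X_0(p-q)+2t_2e_1+2t_1e_2=W(1-pq-e_1e_2).$$
The left side is $\sum X_je_j$. The right side is $W(1-\tau^2+e^2/4-\sum_{j<k}e_je_k)$. Therefore
$$e-\frac\lambda4e^2=\lambda(1-\tau^2)+\frac1X\Big(\sum d_je_j-W\sum_{j<k}e_je_k\Big).\tag{3}$$

Let $e_*(\tau)$ be the smaller root of $e-\frac\lambda4e^2=\lambda(1-\tau^2)$. It is the value of $p-q$ on the hyperbola $p-q=\lambda(1-pq)$. Hence $\int_{-1}^1 e_*\,d\tau=\int(p-q)\,dq=\Phi(\lambda)$.

*Areas.* By Green's formula, $J_1=\int e_1\,dp$, $J_2=\int e_2\,dq$ and $J_0=\int e_0\,d(q-e_1)$. With $I_j=\int e_j\,d\tau$, these become
$$J_j=I_j+\tfrac12\int e_j\,d(e_{j-1}-e_{j+1}).$$
The triangle spanned by a chord and a point of its arc lies in $K$, so $\max e_j\le J_j$. Each $e_k$ rises from $0$ to its maximum and then falls to $0$, so $|\int e_j\,de_k|\le J_jJ_k$. Thus
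$$I_j\ge(1-J/2)J_j,\qquad J\ge\int e\,d\tau-\sum_{j<k}J_jJ_k.\tag{4}$$

*Conclusion.* If $J>1.36\lambda$, we are done. Otherwise $e\le J\le0.2856$. Put $\rho=W/(3b)\le0.53$. By (2), the last term of (3) is at least $(1-\rho J)\sum d_je_j/X\ge0$. The left side of (3) is increasing in $e$ on $[0,2/\lambda]$, with slope at most $1$. So
$$e\ge e_*+(1-\rho J)\sum d_je_j/X.$$
Also (2) gives $\sum_{j<k}J_jJ_k\le\rho J\Theta/\lambda$. Inserting both bounds into (4),
$$J-\Phi(\lambda)\ge\big[(1-\rho J)(1-J/2)-1.36\rho\big]\Theta\ge(0.727-0.721)\,\Theta.\qquad∎$$

## 4. Sampling the boundary

Until Section 7, $N$ is finite. Since $\mathcal K_8\subset\mathcal K_4\subset\mathcal K_2$, we take $n=2$ when $N=8$. Put
$$\phi=\frac{2\pi}{3N},\qquad \chi=\frac{2\pi}3-\phi,\qquad \psi=\chi-\phi,\qquad a=1-\cos\phi,\qquad a'=1-\cos\chi.$$

Let $K\in\mathcal K_n$ be balanced, and put $\xi_k(\theta)=\omega^k\eta(\theta+k\phi)$. Because $N/2\equiv1\pmod3$, this sequence has period $N/2$. It also has period $3N/n$, and hence period $N/n\in\{1,2,4\}$. We expand sequences of period dividing $4$ as $\xi_k=\sum_{l=0}^3\hat\xi_l\,i^{lk}$. Note that
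$$\hat\xi_l(\theta+\phi)=\bar\omega\,i^l\,\hat\xi_l(\theta).\tag{5}$$

**Lemma 3.** *After applying a linear map of determinant $1$ to $K$ (a rotation if $N\ge14$), the sequence $\xi_k=\xi_k(0)$ has the form*
$$\xi_k=-x+(-1)^ky+(-i)^kz,\qquad x\ge0,\quad y,z\in\mathbb C,\tag{6}$$
*with $z=0$ if $N\ge14$.*

*Proof.* Rotating $K$ translates $\theta$. So we need some $\theta$ with $\hat\xi_0\in(-\infty,0]$ and $\hat\xi_1=0$.

Let $N\ge14$. The period divides $2$, so $\hat\xi_1=\hat\xi_3=0$. Suppose $\hat\xi_0(\theta)$ avoids $(-\infty,0]$. By (5) it avoids all three rays $\omega^j(-\infty,0]$. It then stays in one of the three open sectors between them, which contradicts (5).

Let $N=8$. For $|v|<1$, apply the map $\zeta\mapsto(\zeta+v\bar\zeta)/\sqrt{1-|v|^2}$ to $K$. The $\hat\xi_l$ become continuous functions of $(v,\theta)$. Put $V=e^{2i\theta}\hat\xi_1$. This is the mean of $|\alpha|\beta/\bar\alpha$ over the four frames $g_{\theta+k\phi}$, $0\le k\le3$, of the transformed disk.

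The map sends $h=\beta/\bar\alpha$ to $(h+v)/(1+\bar vh)$. The difference between this and $v$ tends to $0$ as $|v|\to1$, uniformly over the critical frames of $K$. So $\operatorname{Re}(\bar vV)>0$ on some circle $|v|=v_0$, for all $\theta$. Thus $V(\cdot,\theta)$ has Brouwer degree $1$ on $|v|<v_0$.

Suppose $\hat\xi_0\notin(-\infty,0]$ at every zero of $V$. By (5), at every zero $\hat\xi_0$ lies in one of the three open sectors. Let $U_0,U_1,U_2$ be the preimages of the sectors in $\{|v|<v_0\}\times\mathbb R$. Then $V$ has no zero on $\partial U_j$. By homotopy invariance, the degree of $V(\cdot,\theta)$ on the slice of $U_j$ does not depend on $\theta$. The shift $\theta\mapsto\theta+\phi$ preserves $V$ and permutes the $U_j$ cyclically. So the three degrees are equal integers with sum $1$, which is impossible. ∎

Call (6) *normal position*. Put $w_k=|\xi_k|^2$ and $r_k=\sqrt{1+w_k}$. The sampled frames are
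$$g_{k\phi}(\zeta)=r_ke^{ik\phi}\zeta+\xi_ke^{-ik\chi}\bar\zeta.$$
The link from $g_{k\phi}$ to $g_{(k+1)\phi}$ has
$$A=e^{i\phi}r_kr_{k+1}-e^{i\chi}\xi_k\bar\xi_{k+1},\qquad u=|r_k\xi_{k+1}-e^{i\psi}r_{k+1}\xi_k|^2.\tag{7}$$
Since $|r_{k+1}-r_k|\le\big||\xi_{k+1}|-|\xi_k|\big|$, the formula $W=\frac{\sqrt3}2\det(g'-g)$ gives
$$W\le\sqrt3\,a\,r_kr_{k+1}.\tag{8}$$
Let $\langle\cdot\rangle$ denote the mean over $k \bmod 3N$. The $3N$ links cover $\partial K$ three times, so
$$|K|=N\big\langle\tfrac32\sigma+S\big\rangle.\tag{9}$$

## 5. The smoothed polygons

We recall the construction in a form that also gives the sharpness examples. Let $L_j$ be the tangent to the unit circle at angle $2\pi j/N+(-1)^jt$. Here $t$ is small, and $t=0$ unless $4\mid N$. The hexagons $\mathcal H_j$ bounded by $\pm L_{j-m},\pm L_j,\pm L_{j+m}$ are all congruent.

Move $\mathcal H_{j-m}$ to $\mathcal H_{j-2m}$ by turning the sides $\pm L_j$ to $\pm L_{j+1}$, keeping the area fixed. The turning side cuts a triangle of constant area from the angle between $L_{j-m}$ and $L_{j+m+1}$. So it envelops a hyperbola with these asymptotes and touches it at its own midpoint. Meanwhile the midpoints of the other sides advance along their lines.

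Repeating these moves, the midpoints trace the boundary of a disk $O_{N,t}$, and $O_{N,0}=O_N$. The six midpoints are the vertices of an inscribed frame of constant determinant. Every segment in $\partial O_{N,t}$ is shorter than every radius, since $2\tan(\pi/N)<\cos(\pi/N)$. So an inscribed frame is determined by $g(1)$: the points $g(\omega)$ and $g(e^{i\pi/3})$ are the ends of the unique chord equal to the vector $g(1)$ and lying to its left. Hence $O_{N,t}$ is balanced after rescaling, and we rescale it accordingly.

Let $t=0$. By symmetry, the frames of the $\mathcal H_j$ are the $g_{k\phi}$, and $\xi_k$ is a real constant $-x_*$. The points $g_0(1)$ and $g_\phi(1)$ lie on a vertical side, so $x_*$ is the zero of
$$f(x)=a\sqrt{1+x^2}-a'x.$$
Thus $x_*=a/\sqrt{a'^2-a^2}$. Stars will denote the data of $O_N$.

From now on, take $b=\sqrt{u_*}$. Formula (7) and the identity $a'-a=\sqrt3\sin(\psi/2)$ give
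$$b=2r_*x_*\sin\frac\psi2=\frac{2aa'}{\sqrt3\,(a+a')}<0.04,\qquad W_*=\tfrac32b,\qquad \sigma_*^2=\sqrt3\,b+\tfrac14b^2.\tag{10}$$
Since $a/a'\le0.0271$, (8) shows that for any sampled disk
$$\max_k|\xi_k|\le0.17\ \Longrightarrow\ W\le\tfrac32(1.0271)(1.0289)\,b<1.59\,b\ \text{ on every link}.\tag{11}$$

Each link of $O_N$ has two straight arcs. For these,
$$t_j=g_0(1)\wedge g_\phi(1)=\sigma_*+r_*x_*(\sin\chi-\sin\phi)=\sigma_*+b/2 .$$
So $d_j=3b$ on the straight arcs and $d_j=0$ on the curved arc. Equation (3) then gives $e=e_*$, and therefore $S=G(W_*,X_*)$. With $\lambda_*=3b/(2\sigma_*+4b)$ we obtain
$$|O_N|=N\big(\tfrac32\sigma_*+G(W_*,X_*)\big),\qquad \delta(O_N)=\frac{\sqrt3N}{16}\big(4\sigma_*+b\,\Phi(\lambda_*)\big).\tag{12}$$

**Linearizing the link bound.** At $(W_*,X_*)$ the partial derivatives of $G$ are
$$G_W=\tfrac14\big(\Phi(\lambda_*)+\lambda_*\Phi'(\lambda_*)\big),\qquad G_X=-\tfrac14\lambda_*^2\Phi'(\lambda_*).$$
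For any link, $1+u=(\operatorname{Re}A)^2+\sigma^2$. Convexity of the squares gives
$$W-W_*\ge\frac{\sqrt3}{2\operatorname{Re}A_*}\big(2\sigma_*(\sigma-\sigma_*)-(u-u_*)\big).$$
By convexity of $G$, every link with $W\le1.59\,b$ satisfies
$$\tfrac32\sigma+G(W,X)\ge\frac{|O_N|}N+\mu\big[(\sigma-\sigma_*)-\kappa(u-u_*)\big],\tag{13}$$
where
$$\mu=\frac32+\frac{\sqrt3\,\sigma_*G_W}{\operatorname{Re}A_*}+G_X,\qquad \mu\kappa=\frac{\sqrt3\,G_W}{2\operatorname{Re}A_*}-\frac{G_X}b .$$

By (10), $\lambda_*<\sigma_*$, $\lambda_*^2\le1.3\,b$ and $\operatorname{Re}A_*\ge0.965$. Also $-G_X\le\lambda_*G_W$ and $G_W\le0.145$. Hence $\mu\ge\frac32$ and $0<\mu\kappa\le0.131+0.449$. In particular,
$$0<\kappa<0.4\quad\text{for all }N.$$

For $N=8$ we need closer values. To the digits shown,
$$b=0.03831,\quad\sigma_*=0.25830,\quad\lambda_*=0.17157,\quad G_W=0.11575,\quad G_X=-0.00999,$$
$$\mu=1.5436,\quad\mu\kappa=0.3645,\quad x_*=0.02708,\quad |O_8|=3.12605.$$
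Thus $0.236<\kappa<0.237$.

## 6. The discrete inequality

**Proposition 4.** *Let $K$ be balanced and in normal position. Assume $|K|\le\pi$ if $N\ge14$, and $|K|\le3.127$ if $N=8$. Put $Y=|y|$ and $Z=|z|$. Then $\max|\xi_k|\le0.17$, and for some absolute constant $c_0>0$,*
$$\Lambda:=\langle\sigma\rangle-\sigma_*-\kappa(\langle u\rangle-u_*)\ \ge\ c_0\big((x-x_*)^2+Y^2+Z^2\big).$$

### 6.1. Common estimates

By (6),
$$\hat w_0=x^2+Y^2+Z^2,\qquad |\hat w_2|\le2xY,\qquad |\hat w_3|\le(x+Y)Z.$$
We have $|r_j-r_k|\le\frac12|w_j-w_k|$ and $2\hat r_0\hat r_2+2\operatorname{Re}\hat r_3^2=\hat w_2$. Therefore
$$1\le\hat r_0\le\sqrt{1+\hat w_0},\qquad|\hat r_3|\le\tfrac12(x+Y)Z,\qquad|\hat r_2|\le xY+|\hat r_3|^2.\tag{14}$$

Put $R=\langle r_kr_{k+1}\rangle=1+\hat w_0-\frac12\langle(r_{k+1}-r_k)^2\rangle$. Parseval's identity and (7) give
$$\langle A\rangle=e^{i\phi}R-e^{i\chi}(x^2-Y^2+iZ^2),\qquad R\ge1+\hat w_0-2x^2Y^2-\tfrac12(x+Y)^2Z^2.\tag{15}$$

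Next put $Q_k=|\xi_{k+1}-e^{i\psi}\xi_k|^2$. Then
$$u=r_kr_{k+1}Q_k-(r_k-r_{k+1})^2(1+r_kr_{k+1})\le\big(1+\tfrac12(w_k+w_{k+1})\big)Q_k.$$
The sequence $w_k+w_{k+1}$ has no mode $l=2$, and it is constant if $z=0$. If $N=8$, then $e^{i\psi}=i$ and $|\hat Q_3|\le2\sqrt2(x+Y)Z$. So in all cases
$$\langle u\rangle\le(1+\hat w_0)\big(2(1-\cos\psi)x^2+2(1+\cos\psi)Y^2+4Z^2\big)+4(x+Y)^2Z^2.\tag{16}$$

The bounds (15) and (16) are equalities when $Y=Z=0$. Their terms not involving $Y$ or $Z$ contribute $\Gamma(x_*^2-x^2)$ to $\Lambda$, where
$$\Gamma=\sin\chi-\sin\phi+2\kappa(1-\cos\psi)(1+x^2+x_*^2).$$

Finally we record the convexity of $K$ at the sample points. Fix $k$, and put $P_j=r_{k+j}e^{ij\phi}+\xi_{k+j}e^{-ij\chi}$ and
$$E(k)=P_0-\tfrac12(P_1+P_{-1}),\qquad T(k)=\tfrac1{2i}(P_1-P_{-1}),$$
$$H(k)=\operatorname{Re}\big(E(k)\overline{T(k)}\big)=\tfrac12(P_0-P_{-1})\wedge(P_1-P_0).$$
If $3\mid k$, then $P_j=e^{-ik\phi}g_{(k+j)\phi}(1)$, so $H(k)\ge0$. Since $H$ has period $4$, it follows that $H(k)\ge0$ for all $k$.

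Write $E_l,T_l,H_l$ for the Fourier coefficients of these three sequences. Then
$$\begin{aligned}
E_l&=\big(1-\cos(\tfrac{l\pi}2+\phi)\big)\hat r_l+\big(1-\cos(\tfrac{l\pi}2-\chi)\big)\hat\xi_l,\\
T_l&=\sin(\tfrac{l\pi}2+\phi)\,\hat r_l+\sin(\tfrac{l\pi}2-\chi)\,\hat\xi_l,\\
2H_l&=\textstyle\sum_j\big(E_{j+l}\bar T_j+T_{j+l}\bar E_j\big).
\end{aligned}$$
In particular,
$$E_0=a\hat r_0-a'x\le f(x)+\tfrac a2(Y^2+Z^2),\qquad T_0=\hat r_0\sin\phi+x\sin\chi.\tag{17}$$

### 6.2. Proof of Proposition 4 for $N\ge14$

Here $Z=0$ and $R=r_0r_1\ge1$. The angles satisfy
$$\phi<0.15,\quad 0.866<\sin\chi<0.931,\quad 0.365<-\cos\chi<0.5,\quad 0.22<-\cos\psi<0.5.$$

By (9), $\langle\sigma\rangle\le\phi$. So (15) gives $Y^2\le x^2+0.2\phi^3$. Then $\operatorname{Re}\langle A\rangle\le1$ gives $R\le(1+0.1\phi^3)/\cos\phi\le1.012$. Hence $w_0+w_1\le R^2-1\le0.025$. In particular $|\xi_k|\le0.17$ and $x\le0.112$.

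By (14), $|E_2|\le0.86Y$ and $|T_2|\le0.95Y$. Also $aT_0/2\le0.002$. So $H_0\ge0$ and (17) give $-f(x)T_0\le0.83Y^2$.

Suppose $x>x_*$. Since $-f'\ge1.35$,
$$(x-x_*)(\sin\phi+0.86x)\le0.62Y^2\le0.62x^2+0.124\phi^3.$$
We have $x_*\le0.37\phi^2$. Thus $x(\sin\phi-0.86x_*)\le0.5\phi^3$, and so $x\le0.53\phi^2$. Consequently
$$x^2-x_*^2\le0.62Y^2\cdot\frac{0.9\phi^2}{\sin\phi}\le0.09Y^2.\tag{18}$$

Whether or not $x>x_*$, we now have $x\le0.012$. By (15), (16) and $\kappa<0.4$,
$$\Lambda\ge\Gamma(x_*^2-x^2)+(0.86-1.6\kappa)Y^2\ge\Gamma(x_*^2-x^2)+0.22Y^2,\qquad 0.7\le\Gamma\le2.1.$$
This proves the claim if $x\le x_*$. If $x>x_*$, then (18) gives $\Lambda\ge0.03Y^2$ and $(x-x_*)^2\le0.09Y^2$, which also proves it. ∎

### 6.3. Proof of Proposition 4 for $N=8$

Write $s=\sin\phi=0.258819\ldots$ and $c=\cos\phi=0.965925\ldots$. Then $\sin\chi=c$ and $\cos\chi=-s$, and
$$\begin{aligned}
E_1&=(1+s)\overline{\hat r_3},& E_2&=(1+c)\hat r_2+(1-s)y,& E_3&=(1-s)\hat r_3+(1+c)z,\\
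T_1&=c\,\overline{\hat r_3},& T_2&=-s\hat r_2+cy,& T_3&=-c\hat r_3+sz.
\end{aligned}$$
Expanding $H_0$, with $1+c-s<1.71$ and $2sc=\frac12$, gives
$$0\le H_0\le E_0T_0+0.716Y^2+0.509Z^2+1.71\big(|\hat r_2|Y+|\hat r_3|Z\big)+\tfrac12|\hat r_3|^2.\tag{19}$$
By (9) and (15),
$$0.0018\ge\langle\sigma\rangle-s\ge-(c-s)x^2+(c+s-2sx^2)Y^2+\big(2s-\tfrac s2(x+Y)^2\big)Z^2.\tag{20}$$

**Step 1: size of the coefficients.** By (15),
$$R+Z^2=c\operatorname{Re}\langle A\rangle+s\langle\sigma\rangle\le1.034.$$
Each $r_kr_{k+1}$ is at least $1$, and hence at most $1.14$. So
$$w_k+w_{k+1}\le(r_kr_{k+1})^2-1\le2.14\,(r_kr_{k+1}-1).$$
Averaging gives $\hat w_0\le0.0375$. In particular $x,Y\le0.194$ and $x+Y\le0.274$.

Now (20) gives
$$1.2Y^2+0.5Z^2\le0.0018+0.7072x^2.$$
Together with (14) and (19), this yields
$$-E_0T_0\le1.05Y^2+0.76Z^2\le0.00274+1.08x^2.$$
On the other hand,
$$-E_0T_0=(1+s)c\,x^2+(1+s-c)\hat r_0x-s(1-c)\hat r_0^2\ge1.21x^2+0.292x-0.0092.$$
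Comparing these, we conclude that
$$x\le0.041,\qquad1.2Y^2+0.5Z^2\le0.003,\qquad Y\le0.05,\qquad Z\le0.078.\tag{21}$$
Thus $|\xi_k|\le x+Y+Z<0.17$ and $\hat w_0\le0.0077$.

With these bounds, (20) and (16) become
$$\langle\sigma\rangle\ge s-(c-s)x^2+1.22Y^2+0.516Z^2,\qquad\langle u\rangle\le2x^2(1+x^2)+2.02Y^2+4.07Z^2.$$
Since $0.236<\kappa<0.237$,
$$\Lambda\ge\Gamma(x_*^2-x^2)+0.74Y^2-0.45Z^2,\qquad1.17\le\Gamma\le1.19.\tag{22}$$

**Step 2: convexity controls $Z$.** By (14) and (21),
$$|\hat r_3|\le0.046Z,\qquad|\hat r_2|\le0.041Y+0.0022Z^2,\qquad|E_0|\le0.035,\qquad T_0\ge s.$$
Hence
$$\begin{aligned}
|E_1|&\le0.058Z,&|E_2|&\le0.822Y+0.0004Z,&|E_3|&\le2.001Z,\\
|T_1|&\le0.045Z,&|T_2|&\le0.977Y+0.0001Z,&|T_3|&\le0.304Z.
\end{aligned}$$
The remaining coefficients of $H$ are
$$\begin{aligned}
H_2&=\operatorname{Re}\big(T_0E_2+E_0T_2+E_3\bar T_1+T_3\bar E_1\big),\\
2H_3&=T_0\big((1+c)z+2\hat r_3\big)+sE_0z+E_1\bar T_2+T_1\bar E_2+E_2\bar T_3+T_2\bar E_3.
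\end{aligned}$$
Apply the triangle inequality to these, and use (17) and (19) for $H_0$. We get
$$\frac{H_0}{T_0}\le f(x)+3.1Y^2+2.3Z^2,\qquad\frac{|H_2|}{T_0}\le0.96Y+0.04Z,\qquad\frac{2|H_3|}{T_0}\ge1.83Z-8.9YZ.\tag{23}$$

The four inequalities $H(k)\ge0$ say that $2|\operatorname{Re}H_3|\le H_0+H_2$ and $2|\operatorname{Im}H_3|\le H_0-H_2$. Since $\sqrt{p^2+q^2}\le p+q/2$ for $p\ge q\ge0$, they imply
$$2|H_3|\le\tfrac32H_0+\tfrac12|H_2|.$$
By (23),
$$(1.81-3.45Z)Z\le1.5f(x)+(0.48+4.65Y+8.9Z)Y.$$
By (21) and Cauchy–Schwarz, $3.45Z\le0.27$ and $4.65Y+8.9Z\le0.73$. Therefore
$$1.54Z\le1.5f(x)+1.21Y.\tag{24}$$

**Step 3: conclusion.** Suppose $x\le x_*$. Then $0\le f(x)\le(1+s)(x_*-x)$, so $f(x)^2\le1.585(x_*^2-x^2)$. By (24) and Cauchy–Schwarz, $Z^2\le1.57(f(x)^2+Y^2)$. Hence
$$0.45Z^2\le1.12(x_*^2-x^2)+0.71Y^2.$$
Now (22) gives $\Lambda\ge0.05(x_*^2-x^2)+0.03Y^2$.

Suppose $x>x_*$. Then $f(x)<0$, and (24) gives $Z^2\le0.62Y^2$. From $H_0\ge0$ and (23),
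$$1.25(x-x_*)\le-f(x)\le4.53Y^2.$$
Since $x+x_*\le0.0681$, we get $x^2-x_*^2\le0.25Y^2$. Now (22) gives $\Lambda\ge0.16Y^2$.

In both cases $(x-x_*)^2+Y^2+Z^2$ is at most an absolute constant times $\Lambda$. ∎

## 7. Proof of the Theorem

Implied constants may depend on $n$.

**Balanced disks.** Let $N$ be finite and let $K\in\mathcal K_n$ be balanced. Put $\varepsilon=|K|-|O_N|$. We claim that
$$\varepsilon\ge0\qquad\text{and}\qquad d(K,O_N)=O(\sqrt\varepsilon).\tag{25}$$

Put $K$ in normal position, and first assume the area bound of Proposition 4. By (11), Lemma 2 applies to every link. By (9) and (13),
$$\varepsilon\ge N\mu\Lambda+N\big\langle S-G(W,X)\big\rangle.\tag{26}$$
Here $\Lambda\ge0$, and $S\ge G(W,X)$ on each link. So $\varepsilon\ge0$.

Applied to the unit circle, where $x=0$, this shows $|O_N|<\pi$ for $N\ge14$. We also have $|O_8|<3.127$. So if the area bound fails, $\varepsilon$ exceeds a positive constant. Since $d\le\log2$, it remains to prove (25) for small $\varepsilon$.

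By (26) and Proposition 4, $\xi_k=-x_*+O(\sqrt\varepsilon)$. So the sampled frames of $K$ are within $O(\sqrt\varepsilon)$ of those of $O_N$. The same holds for the quantities $M_j,C_j,W,X,\lambda,d_j$ of each link. In particular $W$ and $\lambda$ are bounded below.

By (26) and Lemma 2, each link has $J=\Phi(\lambda)+O(\varepsilon)$ and $\Theta=O(\varepsilon)$. On the two arcs that are straight in $O_N$, $d_j$ is close to $3b$. Hence $e_j\le J_j=O(\varepsilon)$ on those arcs. The last term of (3) is then $O(\varepsilon)$, and $e\le J<0.3$, so $e=e_*(\tau)+O(\varepsilon)$.

Thus, at equal values of $\tau$, the numbers $e_0,e_1,e_2,p,q$ are within $O(\sqrt\varepsilon)$ of their values for $O_N$. So are the points $v_j$. The two boundaries are therefore at Hausdorff distance $O(\sqrt\varepsilon)$, which proves (25).

**General disks.** Scale $K\in\mathcal K_n$ so that $D(K)=1$. Put
$$\varepsilon=|K|-|O_N|=\sqrt{12}\,\big(\delta(K)-\delta(O_N)\big),$$
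where $O_\infty$ has radius $1$.

If $N$ is finite, take $K'$ from Lemma 1. If $K'$ is a parallelogram, then $\delta(K)=1$ and the estimate is trivial. Otherwise (25) applies to $K'$.

If $6\mid n$, let $K'$ be the largest centred circular disk in $K$. The orbit of a contact point contains a regular hexagon inscribed in both disks. Hence $D(K')=D(K)=1$ and $K'=O_\infty$.

In either case $|O_N|\le|K'|\le|K|$ and $d(K',O_N)=O(\sqrt\varepsilon)$. Let $t\ge1$ be least with $K\subset tK'$. There is a linear form $\ell$ with $\max_{K'}\ell=1$ and $\max_K\ell=\ell(v)=t$ for some $v\in K$. Put $h=(t-1)/(2t)$. The set $(1-h)v+hK$ lies in $K\cap\{\ell\ge1\}$, so
$$h^2|K|\le|K|-|K'|\le\varepsilon.$$
For small $\varepsilon$ this gives $\log t=O(\sqrt\varepsilon)$, and so $d(K,O_N)=O(\sqrt\varepsilon)$. For the remaining $\varepsilon$ use $d\le\log2$. This proves the inequality.

**Sharpness.** Let $n=2$ or $n\equiv4\pmod6$. Then $4\mid N$, and $O_{N,t}\in\mathcal K_{N/2}\subset\mathcal K_n$. Rotation by $2\pi/N$ maps $O_{N,t}$ to $O_{N,-t}$. So $\delta(O_{N,t})=|O_{N,t}|/\sqrt{12}$ is a smooth even function of $t$, and
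$$\delta(O_{N,t})-\delta(O_N)=O(t^2).$$

Let $d=d(O_{N,t},O_N)$, and choose $L$ with $O_{N,t}\subset LO_N\subset e^dO_{N,t}$. By rotational symmetry, both $O_{N,t}$ and $O_N$ have scalar second-moment matrices. Comparing second moments shows that the singular values of $L$ have ratio at most $e^{2d}$. So $O_{N,t}$ is within Hausdorff distance $O(d)$ of a similar copy of $O_N$.

That copy is invariant under rotation by $2\pi/N$. Hence $O_{N,t}$ is within $O(d)$ of $O_{N,-t}$. But these two disks have straight edges that cross at angle $2|t|$ and extend a fixed distance on both sides of the crossing. Their Hausdorff distance is therefore at least a constant times $|t|$. Thus $|t|=O(d)$, and no exponent below $2$ is possible. ∎
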